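\documentclass[reqno]{amsart}

\usepackage{fullpage,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bp}{\begin{proof}}
\newcommand{\ep}{\end{proof}}
\mathchardef\mhyph="2D
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand\Rep{\operatorname{Rep}}
\newcommand\Tr{\operatorname{Tr}}

\begin{document}

\title{Entropy and Poisson boundaries of discrete quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We establish the entropy criterion for Poisson boundaries for every discrete quantum group and every generating normal state of finite entropy, with no invariance assumption on the state. The asymptotic entropy equals the Furstenberg entropy of the Poisson boundary, and every proper quotient of the boundary has smaller entropy. We then compute the Poisson boundaries of all generating random walks with finite first moment on nonamenable free products of finitely generated discrete quantum groups, and on quantum groups with a hyperbolic length function. The latter include the duals of the free orthogonal, free unitary and quantum permutation groups.
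\end{abstract}

\bigskip

\section*{Introduction}

Following the work of Biane on duals of compact groups~\cite{B}, Izumi~\cite{I1} attached a Poisson boundary to a random walk on a discrete quantum group. Most computations of this boundary concern states that are invariant under the adjoint action of the dual compact quantum group. For such states there is a general theory in the amenable case~\cite{T,NY}, while nonamenable quantum groups have been studied one family at a time. The duals of free orthogonal quantum groups and of quantum automorphism groups were reduced to $SU_q(2)$ by monoidal equivalence~\cite{VVV1,DRVV}. The duals of free unitary quantum groups were treated, for finitely supported invariant states, in~\cite{VVV2}, see also~\cite{MN2}. Malacarne and Neshveyev~\cite{MN1} proved for all generating states that a finite normal quantum subgroup does not affect the boundary, and they drew attention to the shortage of genuinely noncommutative computations.

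For groups, the main tool for such computations is entropy. By the work of Avez~\cite{Av}, Derriennic~\cite{De} and Kaimanovich--Vershik~\cite{KV}, a walk of finite entropy has trivial Poisson boundary exactly when its asymptotic entropy vanishes. Kaimanovich's conditional version of this criterion~\cite{Kai} reduces the identification of the boundary to a volume estimate. In the quantum setting, Hiai and Izumi~\cite{HI} defined an entropy for random walks on fusion algebras, that is, for invariant states. Das and Peterson~\cite{DP} introduced asymptotic and Furstenberg entropies for II$_1$ factors and proved an inequality between them. We are not aware of an entropy criterion for maximality of a boundary in either setting.

In this paper we prove both classical criteria for all discrete quantum groups and all generating normal states of finite entropy (Theorem~\ref{thm:entropy}). The classical proofs do not apply, since positions at different times do not commute, so there are no joint distributions and no conditioned walks. We replace conditional entropy by a relative entropy with respect to an operator valued weight canonically associated with an action. Its additivity comes from a Radon--Nikodym cocycle. The passage to the Poisson boundary uses Frenkel's integral formula~\cite{F}, and the case of equality uses Petz's theorem on sufficient subalgebras~\cite{P}.

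We give two applications, both for arbitrary generating states with finite first moment. For a quantum group with a hyperbolic length function, the Poisson boundary is the horofunction boundary as soon as the drift is positive, which is automatic in the nonamenable case (Theorem~\ref{thm:hyp}). For a nonamenable free product of any two finitely generated discrete quantum groups, it is the quantum space of infinite reduced words (Theorem~\ref{thm:free}). In particular, the boundaries constructed in~\cite{VV,VVV2} for the free orthogonal and unitary quantum groups are the Poisson boundaries of all these walks (Corollary~\ref{cor:free}). To our knowledge this was not known for general noninvariant states, and in the unitary case not even for invariant states of infinite support. Martin boundaries and states of infinite entropy are not considered here.

\bigskip

\section{Entropy of quantum random walks}\label{sec:entropy}

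Let $H$ be a discrete quantum group. We write $M=\ell^\infty(H)=\ell^\infty\mhyph\bigoplus_{s\in I}B(H_s)$, with comultiplication $\Delta$ and counit $\eps$. The unit of $B(H_s)$ is denoted by $z_s$, and $0\in I$ labels the block of the counit. The finite dimensional normal representations $(\pi_U,H_U)$ of $M$ form the rigid C$^*$-tensor category $\Rep\hat H$, for which we follow~\cite{NT}. We write $d(U)$ for the quantum dimension, $d_s=d(U_s)$, $m^t_{rs}$ for the multiplicity of $U_t$ in $U_r\otimes U_s$, and $(R_U,\bar R_U)$ for a standard solution of the conjugate equations. With $\rho$ the Woronowicz character, put
$$
\psi_U(x)=R_U^*(1\otimes x)R_U=\Tr(x\rho^{-1})\ \ \text{for}\ \ x\in B(H_U),\qquad \psi=\sum_{s}d_s\psi_s.
$$
Then $\psi$ is the right Haar weight.

For normal states on $M$ we put $\phi'*\phi=(\phi'\otimes\phi)\Delta$, and denote the convolution powers by $\phi^n$, with $\phi^0=\eps$. A state $\phi$ is \emph{generating} if the supports of the $\phi^n$, $n\ge1$, have supremum $1$. Fix such a state. Then $I$ is countable. The fixed points of $P_\phi=(\phi\otimes\iota)\Delta$ form a von Neumann algebra $H^\infty(H;\phi)$, the \emph{Poisson boundary}, with the product $x\cdot y=\lim_nP_\phi^n(xy)$, see~\cite{I1,I2}. Its matrix order and weak$^*$ topology are inherited from $M$. It is injective, being the range of a ucp projection on $M$, and $\eps$ is a faithful normal state on it.

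By an \emph{action} of $H$ on a von Neumann algebra $B$ we mean a normal unital $*$-homomorphism $\alpha\colon B\to B\bar\otimes M$ with $(\alpha\otimes\iota)\alpha=(\iota\otimes\Delta)\alpha$ and $(\iota\otimes\eps)\alpha=\iota$. We put $\alpha_U=(\iota\otimes\pi_U)\alpha$ and $\omega*\phi=(\omega\otimes\phi)\alpha$, and write $x_s$ for the component of $x$ in $B\otimes B(H_s)$. A \emph{stationary action} is an action together with a faithful normal state $\nu$ such that $\nu*\phi=\nu$. The map $\Delta$ and the state $\eps$ define a stationary action on $H^\infty(H;\phi)$. The invariant von Neumann subalgebras of $H^\infty(H;\phi)$ are called \emph{$\phi$-boundaries}.

Given an action, define completely positive maps $T_U\colon B\otimes B(H_U)\to B$ and an operator valued weight $E$ on $B\bar\otimes M$ by
$$
T_U(x)=(1\otimes R_U^*)(\alpha_{\bar U}\otimes\iota)(x)(1\otimes R_U),\qquad E(x)=\sum_sd_sT_s(x_s).
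$$
The maps $T_U$ clearly commute with equivariant linear maps. For a group, $E(x)=\sum_s\alpha_{s^{-1}}(x_s)$.

\smallskip

Let $D(\sigma\|\tau)$ be Araki's relative entropy of normal positive functionals~\cite{OP}. On a matrix algebra, where we identify functionals with their densities, it equals $\Tr\sigma(\log\sigma-\log\tau)$. If $\sigma\le\tau$ are direct sums of functionals on the blocks $B\otimes B(H_s)$, we define $D(\sigma\|\tau)$ as the sum over the blocks, all terms of which are nonpositive. The \emph{entropy} of a normal state on $M$ is
$$
S(\phi)=-D(\phi\|\psi)=\phi(\log\psi-\log\phi)\in[0,+\infty].
$$
Note that the density $d_s\rho^{-1}$ of $\psi$ is at least $1$. For a stationary action we will see that $\nu\otimes\phi\le\nu E$ and that $\nu E$ restricts to $\psi$ on $1\otimes M$. Hence the \emph{conditional entropy}
$$
S(\phi\mid B)=-D(\nu\otimes\phi\,\|\,\nu E)
$$
lies between $0$ and $S(\phi)$. If $S(\phi)<\infty$, we define the \emph{Furstenberg entropy} by $h_\phi(B)=S(\phi)-S(\phi\mid B)$.

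\begin{theorem}\label{thm:entropy}
Let $H$ be a discrete quantum group and $\phi$ be a generating normal state on $\ell^\infty(H)$ with $S(\phi)<\infty$. Then the limit $h(\phi)=\lim_nS(\phi^n)/n$ exists and equals the Furstenberg entropy of $H^\infty(H;\phi)$. For every $\phi$-boundary $B$ we have
\begin{equation}\label{eq:cond}
\lim_{n\to\infty}\frac1nS(\phi^n\mid B)=h(\phi)-h_\phi(B),
\end{equation}
and this number is zero if and only if $B=H^\infty(H;\phi)$. In particular, the Poisson boundary is trivial if and only if $h(\phi)=0$.
\end{theorem}

For groups, $S(\phi^n\mid B)$ is the entropy of the position at time $n$ conditioned on the boundary point, and the theorem reduces to the results of~\cite{De,KV,Kai}.

We will use the following facts about normal positive functionals on a von Neumann algebra $\NN$.
\begin{enumerate}
\item[(a)] Relative entropy does not increase under composition with a normal ucp map~\cite[Chapter~5]{OP}. Restricting to an abelian subalgebra and using Jensen's inequality, we get, for a state $\sigma\le\tau$ as above and a positive $f\in\prod_sB\otimes B(H_s)$,
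\begin{equation}\label{eq:gibbs}
-D(\sigma\|\tau)\le\sigma(f)+\log\tau(e^{-f}).
\end{equation}
\item[(b)] If $\sigma,\tau$ are faithful and $c\sigma\le\tau\le C\sigma$ with $c>0$, then the Connes cocycle $(D\tau:D\sigma)_t$ has derivative $ik$ at $t=0$ for a self-adjoint $k\in\NN$ with $\log c\le k\le\log C$. Moreover, $D(\omega\|\sigma)=D(\omega\|\tau)+\omega(k)$ for all $\omega$, see~\cite{Ar} and \cite[Chapter~12]{OP}. We write $k=\log\tau-\log\sigma$. By the standard properties of Connes cocycles, these differences satisfy the chain rule, are additive under tensor products, and do not change when both functionals are composed with a faithful normal conditional expectation.
\item[(c)] If $\sigma,\tau$ are faithful, $D(\sigma\|\tau)$ is finite, and it does not decrease under restriction to a von Neumann subalgebra $\NN_0$, then the generalized (Accardi--Cecchini) conditional expectation $F_\sigma\colon\NN\to\NN_0$ defined by $\sigma$ satisfies $\tau F_\sigma=\tau$, see~\cite{P} and \cite[Chapter~9]{OP}.
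\item[(d)] If $\NN$ is injective with separable predual, then, with $\omega_-$ denoting the negative part of $\omega$,
$$
D(\sigma\|\tau)=(\sigma-\tau)(1)+\int_{\mathbb R}\frac{\|((1-t)\sigma+t\tau)_-\|}{|t|(t-1)^2}\,dt.
$$
For matrices this is Frenkel's formula~\cite{F}. In general $\NN$ is generated by an increasing sequence of finite dimensional subalgebras~\cite[Chapter~XVI]{Tak}. Along this sequence the relative entropy~\cite[Chapter~5]{OP} and the integrand increase to their values on $\NN$.
\end{enumerate}

The proof of the theorem is based on four lemmas.

\begin{lemma}\label{lem:T}
For any action the following hold.
\begin{enumerate}
\item[(i)] $T_U(1\otimes x)=\psi_U(x)1$, and $d(U)^{-1}\alpha_UT_U$ is a conditional expectation onto $\alpha_U(B)$.
\item[(ii)] $T_{U\otimes V}=T_V(T_U\otimes\iota)$, and $T_U(x)=\sum_iT_{U_i}(v_i^*xv_i)$ if the isometries $v_i\colon U_i\to U$ decompose $U$.
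\item[(iii)] $x\le d(U)\alpha_U(T_U(x))$ for $x\ge0$. Hence $\omega\otimes\phi\le(\omega*\phi)E$ for all normal states $\omega$ and $\phi$.
\item[(iv)] If $B=M$ and $\alpha=\Delta$, then
$$
E(x)_t=\sum_{r,s}\frac{d_rd_s}{d_t}\sum_vv^*x_{rs}v,
$$
where $v$ runs through an orthonormal basis of isometries $U_t\to U_r\otimes U_s$.
\end{enumerate}
\end{lemma}

\bp
We have $(\alpha_U\otimes\iota)\alpha_V=\alpha_{U\otimes V}$ and $\alpha_{\bar U\otimes U}(a)(1\otimes R_U)=(1\otimes R_U)a$, which gives (i). Part (ii) follows from the formulas for standard solutions for tensor products and direct sums.

For (iii), note that $\alpha_U(T_U(x))$ is the compression of $(\alpha_{U\otimes\bar U}\otimes\iota)(x)$ by $1\otimes\iota_U\otimes R_U$. Keeping only the trivial summand of $U\otimes\bar U$, we get
$$
(\alpha_{U\otimes\bar U}\otimes\iota)(x)\ge d(U)^{-1}(1\otimes\bar R_U\otimes\iota)\,x\,(1\otimes\bar R_U^*\otimes\iota).
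$$
It remains to use $(\bar R_U^*\otimes\iota)(\iota\otimes R_U)=\iota$.

For (iv), decompose $U_t\otimes\bar U_s$ by isometries $w\colon U_r\to U_t\otimes\bar U_s$. By Frobenius reciprocity, the morphisms $(d_t/d_r)^{1/2}(w^*\otimes\iota)(\iota\otimes R_s)$ form an orthonormal basis of isometries $U_t\to U_r\otimes U_s$.
\ep

\begin{lemma}\label{lem:chain}
For normal states $\phi'$ and $\phi$ on $M$ and $\omega=\phi'*\phi$ we have
$$
S(\omega)-D(\phi'\otimes\phi\,\|\,\omega E)=S(\phi')+S(\phi).
$$
\end{lemma}

\bp
Put $d=\sum_sd_sz_s$. By Lemma~\ref{lem:T}(iv), the density of $\omega E$ on $B(H_r)\otimes B(H_s)$ is $d_rd_s\Delta(d^{-1}\omega)$. Since $\rho$ is group-like, the density of $\psi\otimes\psi$ is $d_rd_s\Delta(d^{-1}\psi)$. Put $\kappa_\omega=\log\psi-\log\omega\ge0$, with $\log\omega=0$ on the kernel of $\omega$. The support of $\phi'\otimes\phi$ lies under $\Delta(\operatorname{supp}\omega)$. Therefore the contribution of the block $(r,s)$ to $-D(\phi'\otimes\phi\|\omega E)$ is the value of $\phi'\otimes\phi$ on the corresponding component of
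$$
\kappa_{\phi'}\otimes1+1\otimes\kappa_\phi-\Delta(\kappa_\omega).
$$
This value is nonnegative by Lemma~\ref{lem:T}(iii). Moving the last term to the other side and summing over the blocks gives the result.
\ep

In particular, $S$ is subadditive under convolution, so the limit $h(\phi)$ exists. As in~\cite{MN1}, it is convenient to pass to a faithful state. Put
$$
\tilde\phi=\sum_{n\ge0}2^{-n-1}\phi^n.
$$
Since $P_{\tilde\phi}=(2-P_\phi)^{-1}$, this state has the same Poisson boundary as $\phi$. We have $\tilde\phi^n=\sum_kp_n(k)\phi^k$, where $p_n$ is a probability distribution on $\Z_+$ with mean $n$, and hence with Shannon entropy at most $1+\log(n+1)$. The usual bounds for the von Neumann entropy of a mixture give
$$
0\le S(\tilde\phi^n)-\sum_kp_n(k)S(\phi^k)\le1+\log(n+1).
$$
Therefore $S(\tilde\phi)<\infty$ and $h(\tilde\phi)=h(\phi)$.

The next lemma uses a logarithmic Radon--Nikodym cocycle. Multiplicative cocycles for actions of discrete quantum groups were studied in~\cite{NT1}.

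\begin{lemma}\label{lem:add}
For any stationary action we have $h_{\phi^n}(B)=nh_\phi(B)$ and $h_{\tilde\phi}(B)=h_\phi(B)$.
\end{lemma}

\bp
We first check that $\nu T_s$ and $\nu\otimes\psi_s$ dominate each other up to constants. In one direction this follows from $\nu\otimes\tilde\phi\le\nu E$ and faithfulness of $\tilde\phi$. In the other, the functional $R_s^*\cdot R_s$ on $B(H_{\bar s})\otimes B(H_s)$ is dominated by a multiple $C$ of $\tilde\phi\otimes\psi_s$, whence $\nu T_s\le C(\nu*\tilde\phi)\otimes\psi_s=C\nu\otimes\psi_s$.

By (b) and Lemma~\ref{lem:T}(ii) we can therefore define
$$
\beta_U=\log(\nu\otimes\psi_U)-\log(\nu T_U)\in B\otimes B(H_U).
$$
Both functionals factor through the conditional expectation onto the block diagonal subalgebra defined by a decomposition of $U$. Hence $\beta_U=(\iota\otimes\pi_U)(\beta)$, where $\beta=(\beta_s)_s$.

The functionals $\nu T_U\otimes\psi_V$ and $\nu T_{U\otimes V}$ are the compositions of $\nu\otimes\psi_V$ and $\nu T_V$ with $T_U\otimes\iota$. By Lemma~\ref{lem:T}(i),(iii), this map is a multiple of a faithful conditional expectation, once $B\otimes B(H_V)$ is identified with its image under $\alpha_U\otimes\iota$. Thus
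$$
\log(\nu T_U\otimes\psi_V)-\log(\nu T_{U\otimes V})=(\alpha_U\otimes\iota)(\beta_V).
$$
Also $\log(\nu\otimes\psi_{U\otimes V})-\log(\nu T_U\otimes\psi_V)=\beta_U\otimes1$. Adding these, we get
\begin{equation}\label{eq:cocycle}
(\iota\otimes\Delta)(\beta)=(\alpha\otimes\iota)(\beta)+\beta\otimes1.
\end{equation}

Next, $\beta=1\otimes\kappa_{\tilde\phi}-\gamma$, where $\gamma=\log(\nu E)-\log(\nu\otimes\tilde\phi)$ is defined blockwise and is positive by (b). The values of $\nu\otimes\tilde\phi$ on these two positive elements are $S(\tilde\phi)$ and $S(\tilde\phi\mid B)$, which are finite. As $\phi^n\le2^{n+1}\tilde\phi$, both elements are also integrable with respect to every $\nu\otimes\phi^n$. So all sums below converge absolutely. By (b),
$$
h_\omega(B)=(\nu\otimes\omega)(\beta)\ \ \text{for}\ \ \omega=\phi^n\ \ \text{and}\ \ \omega=\tilde\phi.
$$
Applying $\nu\otimes\phi^n\otimes\phi$ to \eqref{eq:cocycle} and using stationarity, we get $h_{\phi^{n+1}}(B)=h_\phi(B)+h_{\phi^n}(B)$. This proves the first identity, and the second follows from $\sum_nn2^{-n-1}=1$.
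\ep

\begin{lemma}\label{lem:mart}
Assume $\phi\ge\eps/2$. Let $\sigma\le\tau$ be normal positive functionals on $M\otimes B(H_s)$, and put $P=P_\phi\otimes\iota$. Then $D(\sigma P^n\|\tau P^n)$ decreases to the relative entropy of the restrictions of $\sigma$ and $\tau$ to the von Neumann algebra $H^\infty(H;\phi)\otimes B(H_s)$.
\end{lemma}

\bp
For a normal self-adjoint functional $\omega$, the numbers
$$
\|(\omega P^n)_-\|=\sup_{0\le x\le1}-\omega(P^n(x))
$$
decrease, and they are bounded below by the same supremum taken over the $P$-fixed elements. Since $P$ is the average of the identity and a ucp map, we have $\|P^{n+1}-P^n\|\to0$. Hence, if $x_n$ attains the $n$th supremum, then every weak$^*$ cluster point of $P^n(x_n)$ is $P$-fixed. So the lower bound is the limit. The lemma now follows from (d) and dominated convergence, the integral for $n=0$ being finite.
\ep

\bp[Proof of Theorem~\ref{thm:entropy}]
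Identity \eqref{eq:cond} follows from Lemma~\ref{lem:add}. For the other claims we may replace $\phi$ by $\tilde\phi$, and so assume that $\phi$ is faithful and $\phi\ge\eps/2$. Write $H^\infty=H^\infty(H;\phi)$.

Apply Lemma~\ref{lem:mart} to the $s$th components of $\eps\otimes\phi$ and $\phi E$. Since $P_\phi$ is equivariant, composition with $P_\phi^n\otimes\iota$ turns them into the components of $\phi^n\otimes\phi$ and $\phi^{n+1}E$. Their restrictions to $H^\infty\otimes B(H_s)$ are the components of $\eps\otimes\phi$ and $\eps E$. Summing over $s$, we get by monotone convergence that
$$
-D(\phi^n\otimes\phi\,\|\,\phi^{n+1}E)\nearrow S(\phi\mid H^\infty).
$$
By Lemma~\ref{lem:chain} this says that $S(\phi^{n+1})-S(\phi^n)\searrow h_\phi(H^\infty)$. Hence $h(\phi)=h_\phi(H^\infty)$.

Now let $B$ be a $\phi$-boundary with $h_\phi(B)=h_\phi(H^\infty)$. For every $s$, the relative entropy of $\eps\otimes\phi$ and $\eps E$ on $B\otimes B(H_s)$ is at most that on $H^\infty\otimes B(H_s)$. The sums over $s$ are finite and equal, so we have equality for every $s$. The generalized conditional expectation defined by $\eps\otimes\phi$ is $F_\eps\otimes\iota$, where $F_\eps\colon H^\infty\to B$ is the one defined by $\eps$. By (c) we get $\eps T_s(F_\eps\otimes\iota)=\eps T_s$. But
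$$
\eps T_s(a\otimes x)=R_s^*(\pi_{\bar s}(a)\otimes x)R_s\ \ \text{for}\ \ a\in H^\infty,\ x\in B(H_s),
$$
and the right hand side determines $\pi_{\bar s}(a)$. Hence $F_\eps(a)=a$ for all $a$, that is, $B=H^\infty$.

The last statement is the case $B=\C$, for which $h_\phi(B)=0$.
\ep

\bigskip

\section{Hyperbolic length functions}\label{sec:hyp}

A \emph{length function} on $H$ is a map $|\cdot|\colon I\to[0,+\infty)$ such that $|0|=0$, $|\bar s|=|s|$, and $|t|\le|r|+|s|$ whenever $m^t_{rs}\ne0$. Put $L=\sum_s|s|z_s$. We use the notation $L_1=L\otimes1$, $L_2=1\otimes L$, $L_{12}=\Delta(L)$, and similarly for three legs. The elements $L_1$, $L_2$, $L_{12}$ commute and satisfy the triangle inequalities. Define
$$
b=L_{12}-L_1,\qquad Q=L_1+L_2-L_{12}=L_2-b\ge0.
$$
Then $|b|\le L_2$, so every component $b_s\in M\otimes B(H_s)$ is bounded, and
\begin{equation}\label{eq:buse}
(\iota\otimes\Delta)(b)=(\Delta\otimes\iota)(b)+b\otimes1.
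\end{equation}

We call a C$^*$-subalgebra $A\subset M$ \emph{invariant} if $\Delta(A)_s\subset A\otimes B(H_s)$ for all $s$. Let $C(\bar H)$ be the unital C$^*$-algebra generated by $c_0(H)$ and the slices $(\iota\otimes\omega)(b_s)$, $\omega\in B(H_s)^*$. It is invariant by \eqref{eq:buse}. We call $C(\partial H)=C(\bar H)/c_0(H)$ the \emph{horofunction boundary}.

Denote by $\chi_N$ the spectral projection of $L_2+b$ for the interval $[N,+\infty)$. For a group, the value of $L_2+b$ at $(r,s)$ is twice the Gromov product of $s$ and $rs$. Adapting a definition of Roe~\cite{R}, we say that $a\in M$ is a \emph{Gromov function} if
$$
\|(\Delta(a)-1\otimes a)\chi_N\|\to0\ \ \text{as}\ \ N\to\infty,
$$
and the same holds for $a^*$. Let $\GG$ be the set of Gromov functions. We say that the length function is \emph{hyperbolic} if
\begin{enumerate}
\item[(H1)] $b_s\in\GG\otimes B(H_s)$ for all $s\in I$;
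\item[(H2)] for every $\delta>0$ there is $\theta>0$ such that
$$
\sup_{t\in I}\sum_{r,s}m^t_{rs}\frac{d_rd_s}{d_t}\,e^{-\theta(|r|+|s|-|t|)-\delta|s|}<\infty.
$$
\end{enumerate}
By Lemma~\ref{lem:T}(iv), condition (H2) means that $E(e^{-\theta Q-\delta L_2})$ is bounded. It expresses that tubes around geodesics have small volume. Both conditions can be stated in the category $\Rep\hat H$. They are invariant under monoidal equivalence and pass to full tensor subcategories, that is, to quantum subgroups of $H$ with the restricted length function.

A normal state $\phi$ has \emph{finite first moment} if $\phi(L)<\infty$. The sequence $\phi^n(L)$ is then subadditive, and $\ell=\lim_n\phi^n(L)/n$ is called the \emph{drift}. If $C_v=\sum_sd_s^2e^{-v|s|}$ is finite, then \eqref{eq:gibbs} gives $S(\phi^n)\le v\phi^n(L)+\log C_v$. So $\phi$ has finite entropy and
\begin{equation}\label{eq:fund}
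h(\phi)\le v\ell.
\end{equation}
Together with Theorem~\ref{thm:entropy}, this already shows that if $C_v<\infty$ for all $v>0$, then every generating state with finite first moment has trivial Poisson boundary.

\begin{theorem}\label{thm:hyp}
Let $H$ be a discrete quantum group with a hyperbolic length function, and $\phi$ be a generating normal state with finite first moment and drift $\ell$. If $\ell=0$, then the Poisson boundary is trivial. If $\ell>0$, which is always the case for nonamenable $H$, then the states $\phi^n$ converge weakly$^*$ on $C(\bar H)$ to a state $\nu$ vanishing on $c_0(H)$, and the Poisson integral $(\nu\otimes\iota)\Delta$ defines an equivariant isomorphism
$$
\pi_\nu(C(\partial H))''\cong H^\infty(H;\phi).
$$
\end{theorem}

The following three lemmas hold for arbitrary length functions, which need not be proper.

\begin{lemma}\label{lem:gromov}
The set $\GG$ is an invariant unital C$^*$-algebra containing $c_0(H)$. In particular, it suffices to check {\rm(H1)} on a set of representations whose tensor products contain all irreducible ones, and {\rm(H1)} implies $C(\bar H)\subset\GG$.
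\end{lemma}

\bp
The set $\GG$ is a closed self-adjoint subspace. It is an algebra, since $\chi_N$ commutes with $\Delta(M)$ and
$$
\Delta(aa')-1\otimes aa'=(1\otimes a)(\Delta(a')-1\otimes a')+(\Delta(a)-1\otimes a)\Delta(a').
$$
It contains the finitely supported elements, since $L_2+b$ is dominated by both $2L_2$ and $2L_{12}$.

To prove invariance, fix $y\in I$ in the third leg. The elements $L_1,L_2,L_{12},L_{123}$ commute, and so do $L_1,L_2,L_{23},L_{123}$. Hence
$$
\chi_{N+2|y|}\otimes z_y\le1_{[N+|y|,+\infty)}(L_2+L_{123}-L_1)(1\otimes1\otimes z_y)\le(\iota\otimes\Delta)(\chi_N).
$$
As $(\Delta\otimes\iota)\Delta(a)-1\otimes\Delta(a)=(\iota\otimes\Delta)(\Delta(a)-1\otimes a)$, it follows that the slices of $\Delta(a)_y$ lie in $\GG$ for $a\in\GG$. The last claim follows from \eqref{eq:buse}.
\ep

Let $\phi$ be a generating state with finite first moment. Fix a weak$^*$ cluster point $\nu\in M^*$ of the states $m^{-1}\sum_{k<m}\phi^k$, and put $\Theta=(\nu\otimes\iota)\Delta$. This map is the corresponding limit of the Ces\`aro means of $P^k_\phi$. So it is an equivariant ucp map $M\to H^\infty(H;\phi)$, and $\eps\Theta=\nu$. Expressions such as $(\nu\otimes\phi^n)(b)$ are understood as sums over the blocks in the second leg.

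The first part of the next lemma is a version of Furstenberg's formula for the drift, cf.~\cite{KL}.

\begin{lemma}\label{lem:conv}
We have $(\nu\otimes\phi^n)(b)=n\ell$, and hence $(\nu\otimes\phi^n)(Q)=o(n)$. If $\ell>0$, then $(\nu\otimes\phi^n)(\chi_N)\to1$ for every $N$, the states $\phi^n$ converge to $\nu$ on $\GG$, the state $\nu$ vanishes on $c_0(H)$, and $\Theta\colon\GG\to H^\infty(H;\phi)$ is a $*$-homomorphism.
\end{lemma}

\bp
Put $a_n=\phi^n(L)$. Then $(\phi^k\otimes\phi^n)(b)=a_{k+n}-a_k$, and the Ces\`aro means of these numbers in $k$ converge to $n\ell$. Since $\|b_s\|\le|s|$, we can pass to the limit under the sum over $s$. This gives the first claim.

An iterated coproduct of $L$ commutes with the copies of $L$ in the individual legs and is dominated by their sum. In a product state these copies are independent random variables. Splitting $n$ steps into blocks of length $m$ and a remainder, we get $\phi^n((L/n-a_m/m)_+)\to0$ from the classical law of large numbers. Since $a_m/m\to\ell$ and $\phi^n(L/n)\to\ell$, it follows that $\phi^n(|L/n-\ell|)\to0$.

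Assume $\ell>0$. Then $\phi^n(z_s)\to0$ for all $s$, so $\nu$ vanishes on $c_0(H)$. We have $L_2+b=2L_2-Q$. With respect to $\nu\otimes\phi^n$, the variable $L_2/n$ tends to $\ell$ and $Q/n$ tends to $0$ in probability. Hence $(\nu\otimes\phi^n)(\chi_N)\to1$.

Take $a=a^*\in\GG$. By Schwarz's inequality,
\begin{align*}
\phi^n((\Theta(a)-a)^2)^{1/2}&\le(\nu\otimes\phi^n)((\Delta(a)-1\otimes a)^2)^{1/2}\\
&\le\|(\Delta(a)-1\otimes a)\chi_N\|+2\|a\|(\nu\otimes\phi^n)(1-\chi_N)^{1/2}.
\end{align*}
Therefore the left hand side tends to zero. As $\phi^n(\Theta(a))=\nu(a)$, we get $\phi^n(a)\to\nu(a)$. We also get
$$
\eps(\Theta(a)\cdot\Theta(a))=\lim_n\phi^n(\Theta(a)^2)=\lim_n\phi^n(a^2)=\eps(\Theta(a^2)).
$$
Since $\Theta(a)\cdot\Theta(a)\le\Theta(a^2)$ and $\eps$ is faithful on the Poisson boundary, $a$ lies in the multiplicative domain of~$\Theta$.
\ep

The last lemma plays the role of Kaimanovich's ray criterion~\cite{Kai}.

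\begin{lemma}\label{lem:ray}
Assume $\ell>0$ and $S(\phi)<\infty$. Let $A\subset\GG$ be an invariant unital C$^*$-algebra. Then the von Neumann algebra $B$ generated by $\Theta(A)$ is a $\phi$-boundary isomorphic to $\pi_\nu(A)''$. If $f\in\prod_sA\otimes B(H_s)$ is positive and $E(e^{-f})$ is bounded, then
$$
h(\phi)-h_\phi(B)\le\liminf_{n\to\infty}\frac1n(\nu\otimes\phi^n)(f).
$$
\end{lemma}

\bp
The first claim holds because $\Theta$ is an equivariant homomorphism on $A$, $\eps\Theta=\nu$, and $\eps$ is faithful and normal on $B$. Put $\tilde f=(\Theta\otimes\iota)(f)$. Then $e^{-\tilde f}=(\Theta\otimes\iota)(e^{-f})$, so by equivariance
$$
\eps E(e^{-\tilde f})=\sum_sd_s\,\nu(T_s(e^{-f_s}))\le\|E(e^{-f})\|.
$$
By \eqref{eq:gibbs} we get $S(\phi^n\mid B)\le(\nu\otimes\phi^n)(f)+\log\|E(e^{-f})\|$. Now apply \eqref{eq:cond}.
\ep

\bp[Proof of Theorem~\ref{thm:hyp}]
Taking $t=0$ in (H2), we see that $C_v<\infty$ for some $v$. So $S(\phi)<\infty$, and if $\ell=0$, then the boundary is trivial by \eqref{eq:fund} and Theorem~\ref{thm:entropy}. In this case $\Theta(a)=\nu(a)1$ for all $a\in M$, so $\nu$ is an invariant mean and $H$ is amenable.

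If $\ell>0$, apply Lemma~\ref{lem:ray} to $A=C(\bar H)$ and $f=\theta Q+\delta L_2$, with $\delta$ and $\theta$ as in (H2). By Lemma~\ref{lem:conv} we get $h(\phi)-h_\phi(B)\le\delta\ell$. Since $\delta$ is arbitrary, $B=H^\infty(H;\phi)$ by Theorem~\ref{thm:entropy}.
\ep

We next consider the basic quantum example. Estimates of the following kind were obtained by Vaes and Vergnioux~\cite{VV} from the Jones--Wenzl recursion. The one we need follows from the fusion rules alone.

\begin{proposition}\label{prop:TL}
Assume $\hat H$ has the fusion rules of $SU(2)$, so that $I=\Z_+$, and $d_1=q+q^{-1}$ with $0<q<1$. Then the length function $|s|=s$ is hyperbolic.
\end{proposition}

\bp
We have $d_s=[s+1]$, where $[n]=(q^{-n}-q^n)/(q^{-1}-q)$. Below, $C$ denotes various constants depending only on $q$. Since $q^{-s}\le d_s\le Cq^{-s}$, we have $d_rd_s/d_t\le Cq^{-(r+s-t)}$, and (H2) follows.

It suffices to check (H1) for $b_1$. Consider $U_r\otimes U_s\otimes U_1$ with $s\ge1$. Let $\Tr_q$ be the categorical trace, and $p^{12}_t$, $p^{23}_t$, $p^{123}_t$ be the isotypic projections in the indicated legs. We have to estimate
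$$
X=(L_{123}-L_{12})-(L_{23}-L_2),
$$
which is a difference of two symmetries. For $t\ge1$ with $m^t_{rs}=1$ we have $\Tr_q(p^{12}_tX^2)=4(u_++u_-)$, where
$$
u_\pm=\Tr_q(p^{12}_tp^{123}_{t\pm1}p^{23}_{s\mp1}).
$$
Taking the partial trace over the third leg gives $\Tr_q(p^{12}_tp^{23}_{s-1})=d_td_{s-1}/d_s$. The projection $p^{12}_tp^{123}_{t+1}$ is the difference of the spectral projections of $L_{123}$ and $L_{12}$ for $(t,+\infty)$. Therefore, with $j$ running through $t+2,t+4,\dots,r+s$,
$$
u_+=\sum_j\Big(d_{j-1}-\frac{d_jd_{s-1}}{d_s}\Big)=\sum_j\frac{[j-s]}{[s+1]}.
$$
Furthermore,
$$
u_-=d_{t-1}-\Big(\frac{d_td_{s-1}}{d_s}-u_+\Big)=u_++\frac{[t-s]}{[s+1]}.
$$
As $|j-s|\le r$ and $|t-s|\le r$, we get $u_++u_-\le Cq^{s-r}$. Every nonzero intertwining projection under $p^{12}_t$ has trace at least $d_{t-1}$, so
$$
\|Xp^{12}_t\|^2\le Cq^{s+t-r}.
$$
For $N>0$ the condition $s+t-r\ge N$ forces $s,t\ge1$. Summing over these $t$, we obtain $\|X(\chi_N\otimes1)\|\le Cq^{N/2}$, uniformly in $r$ and $s$.
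\ep

The proposition applies to the duals of the free orthogonal quantum groups $A_o(F)$ of quantum dimension greater than $2$. Passing to the even part, it applies to the duals of the quantum automorphism groups considered in~\cite{DRVV}, including $S_N^+$ for $N\ge5$.

\begin{example}\label{ex:groups}
By~\cite{NS}, a nonelementary hyperbolic group has a length function, quasi-isometric to the word length, for which the Gromov product $(g|h)=\frac12(|g|+|h|-|gh^{-1}|)$ satisfies $e^{-(g|h)}\le e^{-(g|k)}+e^{-(k|h)}$. Since $b_y(g)=|y|-2(g|y^{-1})$, this gives (H1). It also shows that, for a fixed $t$, the elements $s$ with $m\le|s|<m+1$ and $|ts^{-1}|+|s|-|t|\le j$ form a set of diameter at most $j+4$. This gives (H2).
\end{example}

\begin{example}\label{ex:poly}
Assume $H$ has polynomial growth, meaning that $\sum_{\|s\|\le n}d_s^2$ is polynomially bounded for a word length $\|\cdot\|$. Then $|s|=\log(1+\|s\|)$ is hyperbolic. Indeed, $b_s\in c_0(H)\otimes B(H_s)$. Furthermore, if $m^t_{rs}\ne0$, then $e^{-(|r|+|s|-|t|)}\le2/(1+\min(\|r\|,\|s\|))$. Since $\sum_rm^t_{rs}d_r=d_sd_t$, and similarly for the sum over $s$, the sum in (H2) is at most $2^{\theta+1}\sum_sd_s^2(1+\|s\|)^{-\theta}$, which is finite for large $\theta$.
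\end{example}

\bigskip

\section{Free products}\label{sec:free}

Let $H=G_1*G_2$ be a free product of discrete quantum groups, with index sets $I_1$ and $I_2$. By~\cite{W}, $I$ is the set of reduced words in the letters from $I_1\setminus\{0\}$ and $I_2\setminus\{0\}$, and $U_w$ is the tensor product of the letters of~$w$. The irreducible summands $U_t$ of $U_r\otimes U_s$ correspond to factorizations
\begin{equation}\label{eq:words}
r=r'r_0u,\qquad s=\bar us_0s',\qquad t=r't_0s'.
\end{equation}
Here either $r_0,s_0,t_0$ are all empty, or they are letters from the same factor and we are given a summand $U_{t_0}$ of $U_{r_0}\otimes U_{s_0}$. The corresponding isometry acts as the identity on $H_{r'}$ and $H_{s'}$, and $d_rd_s/d_t=d_u^2d_{r_0}d_{s_0}/d_{t_0}$. Length functions on the factors define one on $H$ by summing over the letters.

Let $A_k\subset M$ be the von Neumann algebra of elements that depend only on the last $k$ letters. In other words, $a\in A_k$ if $a_{tw}=1\otimes a_w$ whenever the word $tw$ is reduced and $w$ has $k$ letters. Let $A$ be the norm closure of $\bigcup_kA_k$. For every letter $y$ we have $\Delta(A_k)_y\subset A_{k+1}\otimes B(H_y)$, so $A$ is invariant.

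\begin{theorem}\label{thm:free}
Let $H=G_1*G_2$ be a nonamenable free product of finitely generated discrete quantum groups, and $\phi$ be a generating normal state with finite first moment with respect to a word length. Then the states $\phi^n$ converge in norm on every $A_k$. If $\nu$ is the limit state on $A$, then the Poisson integral defines an equivariant isomorphism $\pi_\nu(A)''\cong H^\infty(H;\phi)$.
\end{theorem}

For groups, $\pi_\nu(A)''$ is the algebra of bounded measurable functions on the space of infinite reduced words.

We take the word length $|\cdot|$ obtained by summing word lengths on the factors. For an integer $c\ge1$ we also consider the length function
$$
|w_1\dots w_m|_c=\sum_i\min(|w_i|,c),
$$
and denote the associated objects by $L^{(c)}$, $b^{(c)}$ and $\ell_c$. Thus $|w|_1$ is the number of letters of $w$.

The first step is to show that the number of letters grows linearly. We apply the classical harmonic cocycle argument to a path cocycle, cf.~\cite{Ve}.

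\begin{lemma}\label{lem:drift}
We have $\ell_1>0$.
\end{lemma}

\bp
Let $\xi_0\in L^2(\hat H)$ be the cyclic vector for the Haar state and $\hat\eps$ be the counit of $\C[\hat H]$. We now view $U_s$ as a unitary in $B(H_s)\otimes B(L^2(\hat H))$ and put $W=(U_s)_s$, so that $(\Delta\otimes\iota)(W)=W_{13}W_{23}$.

Since $\C[\hat H]$ is a free product of algebras, there is a unique linear map $\eta\colon\C[\hat H]\to L^2(\hat H)$ such that $\eta(aa')=a\eta(a')+\eta(a)\hat\eps(a')$, $\eta=0$ on $\C[\hat G_1]$, and $\eta(a)=(a-\hat\eps(a))\xi_0$ on $\C[\hat G_2]$. The operators $J_s=(\iota\otimes\eta)(U_s)\colon H_s\to H_s\otimes L^2(\hat H)$ satisfy
\begin{equation}\label{eq:J}
(\Delta\otimes\iota)(J)=W_{13}J_{23}+J_{13}.
\end{equation}
For $w=w_1\dots w_m$ this gives
$$
J_w=\sum_{j:\,w_j\in I_2}(U_{w_1\dots w_j}-U_{w_1\dots w_{j-1}})(\,\cdot\otimes\xi_0).
$$
By the orthogonality relations, the isometries in this sum have mutually orthogonal ranges. Hence $J_w^*J_w$ is twice the number of letters of $w$ from $I_2$. So $J$ is unbounded and $J^*J\le L^{(1)}+1$.

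Put $\lambda=(\phi\otimes\iota)(W)$. We claim that $1-\lambda$ is invertible. Otherwise, as $\|\lambda\|\le1$, there are unit vectors $\xi_i$ with $(\lambda^n\xi_i,\xi_i)\to1$ for every $n$. Since $\lambda^n=(\phi^n\otimes\iota)(W)$ and $\phi$ is generating, we get $(U_s-1)(\,\cdot\otimes\xi_i)\to0$ for all $s$. Then $\hat\eps$ is bounded on the reduced C$^*$-algebra of $\hat H$, which implies that $H$ is amenable~\cite{BT}.

Put $\xi=(1-\lambda)^{-1}(\phi\otimes\iota)(J)$ and $K=J+(W-1)(\,\cdot\otimes\xi)$. Then $K$ satisfies \eqref{eq:J} and $(\phi\otimes\iota)(K)=0$. The cross terms therefore vanish when we compute $\phi^{n+1}(K^*K)$ using \eqref{eq:J}, and we get
$$
\phi^n(K^*K)=n\,\phi(K^*K).
$$
If $\phi(K^*K)=0$, then $K=0$ because $\phi$ is generating, and so $J$ is bounded, which is false. Since $J-K$ is bounded, we conclude that $\ell_1\ge\phi(K^*K)>0$.
\ep

\bp[Proof of Theorem~\ref{thm:free}]
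Let $\GG$ and $\chi_N$ be defined by the length function $|\cdot|_1$, and let $\nu$ and $\Theta$ be as in Section~\ref{sec:hyp}. On the summand \eqref{eq:words} we have $|s|_1+|t|_1-|r|_1\le2|s'|_1+1$. Hence $(\Delta(a)-1\otimes a)\chi_{2k}=0$ for $a\in A_k$. Thus $A\subset\GG$, and for $a\in A_k$ we have
$$
|\nu(a)-\phi^n(a)|=|(\nu\otimes\phi^n)(\Delta(a)-1\otimes a)|\le2\|a\|(\nu\otimes\phi^n)(1-\chi_{2k})^{1/2}.
$$
By Lemmas~\ref{lem:drift} and~\ref{lem:conv} it follows that $\phi^n\to\nu$ in norm on $A_k$. In particular, $\nu$ is normal on $A_k$.

If $y$ has $k$ letters, then $b_y$ and $b^{(c)}_y$ lie in $A_k\otimes B(H_y)$ and have norm at most $|y|$. For $c\ge|y|$ they agree on all words whose last $k$ letters have length at most $c-|y|$. By normality of $\nu$ on $A_k$, dominated convergence and Lemma~\ref{lem:conv},
$$
\ell_c=(\nu\otimes\phi)(b^{(c)})\to(\nu\otimes\phi)(b)=\ell\ \ \text{as}\ \ c\to\infty.
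$$

Since $H$ is finitely generated, we can choose $\theta$ with $\sum_wd_w^2e^{-\theta|w|}<\infty$. In particular, $S(\phi)<\infty$. For $\delta>0$ put
$$
f=\theta Q+\theta\,1\otimes(L-L^{(c)})+\delta L_2,
$$
where $Q$ is defined by the word length. On the summand \eqref{eq:words}, the value of $f$ is at least $2\theta|u|+\theta(|s_0|-c)_++\delta|s'|_1$. For a fixed $t$, the word $s'$ is determined by $|s'|_1$, and $t_0$ is either empty or the letter preceding $s'$. We also have $\sum_{r_0}m^{t_0}_{r_0s_0}d_{r_0}\le d_{s_0}d_{t_0}$. Therefore
$$
E(e^{-f})\le\Big(\sum_ud_u^2e^{-2\theta|u|}\Big)\Big(1+\sum_{s_0}d_{s_0}^2e^{-\theta(|s_0|-c)_+}\Big)\sum_{j\ge0}e^{-\delta j}<\infty.
$$
Let $B$ be the $\phi$-boundary generated by $\Theta(A)$. By Lemma~\ref{lem:conv}, applied to the word length, and Lemma~\ref{lem:ray} we get
$$
h(\phi)-h_\phi(B)\le\theta(\ell-\ell_c)+\delta\ell.
$$
Letting $c\to\infty$ and $\delta\to0$, we conclude by Theorem~\ref{thm:entropy} that $B=H^\infty(H;\phi)$.
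\ep

To treat quantum subgroups of free products we return to hyperbolicity.

\begin{proposition}\label{prop:free}
If length functions on $G_1$ and $G_2$ satisfy {\rm(H1)}, then so does the induced length function on $G_1*G_2$. If they are hyperbolic and vanish only at $0$, then the induced length function is hyperbolic.
\end{proposition}

\bp
By Lemma~\ref{lem:gromov} it suffices to check (H1) for a letter $y\in I_i$. On words ending in a letter from $I_i$, the element $b_y$ acts as the corresponding element for $G_i$ on that letter and $H_y$. On all other words it equals $|y|$.

Consider $(\Delta\otimes\iota)(b_y)-1\otimes b_y$ on the summand \eqref{eq:words}. It vanishes if $s'$ is nonempty, or if $s_0$ is a letter from the other factor. If both $s'$ and $s_0$ are empty, then $L_2+b=0$ on this summand. In the remaining case $s_0$ is the last letter of $s$, and $L_2+b=|s_0|+|t_0|-|r_0|$. After the cancellation of $u$, our operator is then the corresponding operator for $G_i$ on $H_{r_0}\otimes H_{s_0}\otimes H_y$. This proves (H1).

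Now assume the length functions are hyperbolic and vanish only at $0$. Condition (H2) with $t=0$ shows that all letters have length at least some $c_0>0$. It also shows that $\sum_{s\in I_i\setminus\{0\}}d_s^2e^{-2\theta|s|}<1$ for $i=1,2$ and large $\theta$, so that $\sum_ud_u^2e^{-2\theta|u|}<\infty$. Fix $\delta$, take $\theta$ large, and let $C_1,C_2$ be the suprema in (H2) for the factors. By \eqref{eq:words}, the sum in (H2) for $G_1*G_2$ is at most
$$
\Big(\sum_ud_u^2e^{-2\theta|u|}\Big)(1+C_1+C_2)\sum_{j\ge0}e^{-\delta c_0j}<\infty.\qedhere
$$
\ep

We can now deal with the free quantum groups. Let $H$ be the dual of $A_o(F)$ or $A_u(F)$, and assume that the fundamental representation has quantum dimension $q+q^{-1}>2$. Then $I$ is the free monoid on one or two letters, respectively~\cite{Ba}, and we use the word length. For $t=rs$ there is an isometric intertwiner $V\colon H_t\to H_r\otimes H_s$, unique up to a phase. For $a\in B(H_s)$ define $\Psi_s(a)\in M$ by $\Psi_s(a)_t=V^*(1\otimes a)V$ if $t$ ends in $s$, and $\Psi_s(a)_t=0$ otherwise. It is shown in~\cite{VV,VVV2}, with left and right interchanged, that the closed linear span $\mathcal B$ of $c_0(H)$ and these elements is an invariant C$^*$-algebra. Put $\mathcal B_\infty=\mathcal B/c_0(H)$.

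\begin{corollary}\label{cor:free}
Let $H$ be as above and nonamenable. Then, for every generating normal state $\phi$ with finite first moment, the states $\phi^n$ converge on $\mathcal B$ to a state $\nu$ on $\mathcal B_\infty$, and $H^\infty(H;\phi)\cong\pi_\nu(\mathcal B_\infty)''$.
\end{corollary}

\bp
We first check that the word length is hyperbolic. In the orthogonal case this is Proposition~\ref{prop:TL}. In the unitary case, $\Rep\hat H$ is equivalent to the full subcategory of the representation category of the dual of $\Z*\widehat{SU_q(2)}$ generated by $z\otimes U_1$, where $z$ generates $\Z$, see~\cite{Ba,BDRV}. The word length is induced by the zero length function on $\Z$ and the usual one on $\widehat{SU_q(2)}$. So (H1) follows from Propositions~\ref{prop:TL} and~\ref{prop:free}.

For (H2), recall that the summands of $U_r\otimes U_s$ are the representations $U_{r's'}$ with $r=r'u$ and $s=\bar us'$. The dimension of a word is the product of the numbers $[m+1]$ over its maximal alternating blocks, $m$ being the length of the block. Hence $d_{r'}d_{s'}\le Cd_{r's'}$, and $d_rd_s/d_{r's'}\le C(q+q^{-1})^{2|u|}$. As there are $2^j$ words $u$ of length $j$, condition (H2) follows.

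By Theorem~\ref{thm:hyp} it remains to show that $C(\bar H)=\mathcal B$. Let $p\in C(\bar H)\otimes B(H_s)$ be the spectral projection of $b_s$ for the eigenvalue $|s|$. By Lemma~\ref{lem:T}(iv), for $a\in B(H_s)$ we have
$$
T_s(p(1\otimes a)p)=T_s(p)\Psi_s(a).
$$
Here $T_s(p)$ is the central element equal to $d_r/d_t\ge1/d_s$ at $t=rs$ and to zero on the other words. Since $T_s$ maps $C(\bar H)\otimes B(H_s)$ into $C(\bar H)$, we get $\Psi_s(a)\in C(\bar H)$.

Conversely, let $s$ be a letter. On the words $t=rs$, the projection $(1-b_{\bar s})/2$ equals
$$
\frac{d_r}{d_t}(V^*\otimes\iota)(1\otimes\bar R_s\bar R_s^*)(V\otimes\iota),
$$
and on the other words it is zero. So its slices have the form $T_s(p)\Psi_s(a)$. We have $d_r/d_t=[m]/[m+1]$, where $m$ is the length of the last alternating block of $t$ (in the orthogonal case, $m=|t|$). Therefore $T_s(p)$ is a uniform limit of functions depending on finitely many last letters, and so lies in $\mathcal B$. Thus $b_{\bar s}\in\mathcal B\otimes B(H_{\bar s})$. By \eqref{eq:buse} and invariance of $\mathcal B$, the same is true for all components of $b$.
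\ep

When $H$ in this corollary is of Kac type, the moment assumption is exactly the finiteness of entropy, since $S(\phi)\ge\sum_s\phi(z_s)\log d_s$ and $d_s$ grows exponentially with $|s|$.

\begin{example}
Let $G$ be a compact matrix quantum group of Kac type and $N\ge4$. By~\cite{LT}, the representation category of the free wreath product $G\wr_*S_N^+$ is a full subcategory of that of the free product of $G$ and $SU_q(2)$, where $q+q^{-1}=\sqrt N$. Assume the dual of $G$ has a hyperbolic length function vanishing only at $0$. For instance, it can be a hyperbolic group or a quantum group of polynomial growth. Then, by Propositions~\ref{prop:TL} and~\ref{prop:free} and Example~\ref{ex:poly}, the dual of $G\wr_*S_N^+$ also has a hyperbolic length function, and Theorem~\ref{thm:hyp} computes its Poisson boundaries. This covers the quantum reflection groups, including the free hyperoctahedral quantum groups $H_N^+$.

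By~\cite[Theorem~1.1]{MN1}, all our computations extend to extensions of these discrete quantum groups by finite normal quantum subgroups.
\end{example}

\bigskip

\end{document}
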